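\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[bookmarks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\Up}{\Upsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\grad}{grad}
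\DeclareMathOperator{\Div}{div}

\begin{document}
\title[Spin Fill-Ins of Tori]{Spin Fill-Ins of Tori and the Horowitz--Myers Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge 3$, and equip $\Sigma=S^1\times T^{n-2}$ with a flat product metric and with the spin structure that is antiperiodic along $S^1$ and periodic along $T^{n-2}$. We prove the Horowitz--Myers conjecture, including the rigidity statement, for all spin manifolds with conformal infinity $\Sigma$ and scalar curvature at least $-n(n-1)$. We also determine the largest total mean curvature of a mean convex spin fill-in of $\Sigma$. In contrast with earlier work, nothing else is assumed about the topology of the interior. The factor $T^{n-2}$ may be replaced by any closed manifold with a parallel spinor, and for an arbitrary flat spin torus we obtain bounds in terms of the first Dirac eigenvalue. The proof is a version of Witten's argument in which a pair of spinors solves a nonlinear Dirac equation.
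\end{abstract}

\maketitle

\section{Introduction}
A lower bound for the scalar curvature of a compact manifold restricts how large the mean curvature of its boundary can be. The model case is the theorem of Shi and Tam \cite{Shi-Tam}: a strictly convex domain in $\bR^n$ has the largest total mean curvature among all mean convex spin fill-ins of its boundary with non-negative scalar curvature. Gromov \cite{Gromov} conjectured that the total mean curvature is always bounded in terms of the boundary metric and a lower bound for the scalar curvature. A lower bound for the mean curvature has to be added to the hypotheses \cite{Baer-2}. In this form the conjecture was proved for mean convex spheres by Shi, Wang and Wei \cite{SWW}, and for spin fill-ins by B\"ar \cite{Baer} and by Frenck, Hanke and Hirsch \cite{FHH}. These general results do not identify the best constant, which is governed by a positive mass theorem. For flat tori, the relevant statement is a conjecture of Horowitz and Myers.

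Let $(\Sigma,\gamma)$ be a closed connected Ricci-flat manifold of dimension $n-1\ge 2$, and let $\bar g=r^{-2}dr^2+r^2\gamma$. A connected Riemannian manifold $(M,g)$, possibly with compact boundary, is called \emph{asymptotically locally hyperbolic} with conformal infinity $(\Sigma,\gamma)$ if the complement of a compact set is identified with $(r_0,\infty)\times\Sigma$ and
\begin{equation}\label{eqn:ALH}
|g-\bar g-r^{2-n}Q|_{\bar g}+|\bar D(g-\bar g-r^{2-n}Q)|_{\bar g}=o(r^{-n})
\end{equation}
for some smooth symmetric $(0,2)$-tensor $Q$ on $\Sigma$. We normalize the mass by
\[
m(M,g)=\frac{n}{\vol(\Sigma)}\int_\Sigma \tr_\gamma Q\,d\vol_\gamma .
\]
If $(N,g_N)$ is closed and Ricci-flat of dimension $n-2$, the \emph{Horowitz--Myers metric} over $N$ is
\begin{equation}\label{eqn:HM}
g_{\rm HM}=\frac{d\Up^2}{\Up^2(1-\Up^{-n})}+\frac{4}{n^2}\,\Up^2(1-\Up^{-n})\,d\vartheta^2+\Up^2g_N,
\end{equation}
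where $\Up\ge 1$ and $\vartheta\in\bR/2\pi\bZ$. It is a smooth metric on $\bR^2\times N$ with scalar curvature $-n(n-1)$. Let $S^1_L$ denote the circle of length $L$. After rescaling $g_N$ and changing the radial coordinate, $g_{\rm HM}$ has conformal infinity $S^1_L\times N$ and mass $-(\frac{4\pi}{nL})^n$.

\begin{conjecture}[Horowitz--Myers \cite{HM}]\label{conj:HM}
Let $N$ be a flat torus. Among all complete manifolds with $R_g\ge -n(n-1)$ and the same asymptotic structure as $g_{\rm HM}$, the metric $g_{\rm HM}$ is the unique one of least mass.
\end{conjecture}

If $N$ contains a closed geodesic shorter than $L$, then filling in that circle gives a smaller mass. Hence one must either exclude such tori or regard the spin structure as a part of the asymptotic structure. The second point of view matches the origin of the conjecture, a gauge theory whose fermions are antiperiodic around $S^1_L$. Horowitz and Myers point out that this spin structure is what prevents the use of Witten's argument \cite{Witten}. They place no restriction on the topology of the interior.

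The conjecture was verified for multiply warped products in \cite{BCHMN}. Brendle and Hung then proved it under a topological assumption.

\begin{theorem}[Brendle--Hung \cite{BH}]\label{thm:BH}
Let $3\le n\le 7$ and let $\gamma$ be a flat metric on $\Sigma=S^1\times T^{n-2}$. Let $(M,g)$ be an orientable asymptotically locally hyperbolic manifold without boundary, with conformal infinity $(\Sigma,\gamma)$. Suppose that
\begin{itemize}
\item $R_g\ge -n(n-1)$.
\item The projection $\Sigma\to T^{n-2}$ extends to a map $M\to T^{n-2}$.
\end{itemize}
Then $m(M,g)\ge -(\frac{4\pi}{n\sigma})^n$, where $\sigma$ is the length of the shortest closed curve in $\Sigma$ whose projection to $S^1$ has non-zero degree.
\end{theorem}

The equality case was treated in \cite{BH-2}, following earlier work of Woolgar \cite{Woolgar}. The corresponding statement for fill-ins is due to Y.~Wang.

\begin{theorem}[Wang \cite{YWang}]\label{thm:Wang}
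Let $n$, $\gamma$ and $\sigma$ be as above. If $g$ is a metric on $B^2\times T^{n-2}$ with boundary metric $\gamma$, $R_g\ge -n(n-1)$ and $H>0$, then
\[
\frac{1}{\vol(\Sigma)}\int_\Sigma H\,d\vol_\gamma\le n-1+\frac12\Big(\frac{4\pi}{n\sigma}\Big)^n .
\]
\end{theorem}

Both theorems rest on a slicing of the manifold by minimal hypersurfaces, and the map to $T^{n-2}$ is what produces the slices. For $n\ge4$ this is a real restriction. Surgery along $n-2$ circles turns $\bR^2\times T^{n-2}$ into a simply connected spin manifold with the same spin structure at infinity, and on this manifold the slicing cannot begin.

In this paper we remove the topological assumption for spin manifolds, in every dimension. Mean curvature is always taken with respect to the outward normal. In the next two theorems, $N$ is a closed connected spin manifold of dimension $n-2\ge 1$ with a non-zero parallel spinor. For example, $N$ may be any flat torus with its periodic spin structure, a K3 surface with a Ricci-flat K\"ahler metric, or a Calabi--Yau manifold. We give $\Sigma=S^1_L\times N$ the product metric $\gamma$ and the product spin structure which is antiperiodic along $S^1_L$.

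\begin{theorem}\label{thm:main-mass}
Let $(M,g)$ be an asymptotically locally hyperbolic spin manifold with conformal infinity $\Sigma=S^1_L\times N$, inducing the given spin structure on $\Sigma$. Suppose that $R_g\ge -n(n-1)$, and that $H\ge -(n-1)$ on $\p M$ if $\p M\neq\emptyset$. Then
\[
m(M,g)\ge -\Big(\frac{4\pi}{nL}\Big)^n .
\]
If equality holds, then $(M,g)$ is isometric to the Horowitz--Myers metric over a closed Ricci-flat manifold, which is a flat torus if $N$ is.
\end{theorem}

To state the result for fill-ins, we put $\kappa=\frac{n}{n-1}$ and define, for $b\ge 0$,
\[
W(b)=\max_{0\le s\le 1}\Big(bs+(n-1)\sqrt{1-s^\kappa}\Big).
\]
The inequality $\sqrt{1-x}\le 1-\frac x2$ and Young's inequality give
\begin{equation}\label{eqn:W}
n-1\le W(b)\le n-1+\min\Big\{b,\ \frac12\Big(\frac{2b}{n}\Big)^n\Big\}.
\end{equation}
For $b>0$, the number $W(b)$ is the mean curvature of the level set of $\Up$ in \eqref{eqn:HM} on which the $\vartheta$-circles have length $2\pi/b$; see Section \ref{sec:extension}.

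\begin{theorem}\label{thm:main-fill-in}
Let $(\Omega,g)$ be a compact spin manifold whose boundary is $\Sigma=S^1_L\times N$, with the given metric and spin structure. If $R_g\ge -n(n-1)$ and $H>0$, then
\[
\frac{1}{\vol(\Sigma)}\int_\Sigma H\,d\vol_\gamma\le W\Big(\frac{2\pi}{L}\Big).
\]
For every $L$, equality holds for a sublevel set of $\Up$ in a Horowitz--Myers metric.
\end{theorem}

We also obtain estimates for every flat torus $\Sigma=\bR^{n-1}/\Lambda$ and every spin structure. Let $X$ be a spin manifold with conformal infinity or boundary $\Sigma$. The induced spin structure is described by a homomorphism $\epsilon:\Lambda\to\bZ/2$, where $\epsilon(v)=1$ if spinors are antiperiodic along $v$. Let $K$ be the kernel of $\Lambda=H_1(\Sigma;\bZ)\to H_1(X;\bZ)$, and set
\[
b_X=\min\big\{|\omega|:\ \omega\in(\bR^{n-1})^*,\ \omega(v)\in 2\pi\epsilon(v)+4\pi\bZ\ \text{ for all }v\in K\big\}.
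\]
Replacing $K$ by $\Lambda$ gives $2\lambda$, where $\lambda$ is the smallest absolute value of a Dirac eigenvalue of $\Sigma$. Hence $b_X\le 2\lambda$.

\begin{theorem}\label{thm:tori}
Let $n\ge3$ and let $(\Sigma,\gamma)$ be a flat torus of dimension $n-1$.
\begin{enumerate}[(i)]
\item If $(M,g)$ is an asymptotically locally hyperbolic spin manifold without boundary, with conformal infinity $(\Sigma,\gamma)$ and $R_g\ge -n(n-1)$, then
\[
m(M,g)\ge -\Big(\frac{2b_M}{n}\Big)^n\ge -\Big(\frac{4\lambda}{n}\Big)^n .
\]
\item If $(\Omega,g)$ is a spin fill-in of $(\Sigma,\gamma)$ with $R_g\ge -n(n-1)$ and $H>0$, then
\[
\frac1{\vol(\Sigma)}\int_\Sigma H\,d\vol_\gamma\le W(b_\Omega)\le W(2\lambda).
\]
\end{enumerate}
\end{theorem}

If $K$ is generated by one vector $v\ne0$, then $b_X\le 2\pi/|v|$. Under the assumptions of Theorems \ref{thm:BH} and \ref{thm:Wang}, $K$ is trivial or is generated by a vector of length at least $\sigma$. Thus Theorem \ref{thm:tori} contains Theorem \ref{thm:Wang} and the spin case of Theorem \ref{thm:BH}, without the restriction $n\le7$. In the situation of (ii), the previous bound for arbitrary spin fill-ins was $4\lambda+n-1$, due to B\"ar \cite{Baer}, whose theorem also allows $H$ to change sign.

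\begin{remark}
Two cases of Conjecture \ref{conj:HM} are not settled here. We say nothing about non-spin manifolds. Moreover, if a rectangular torus has several null-homologous antiperiodic circles, of lengths $L_j$, then $b_M=2\pi(\sum L_j^{-2})^{1/2}$. This exceeds the value $2\pi/\min L_j$ that one expects.
\end{remark}

All three theorems follow from two statements in which the hypothesis on $\Sigma$ takes the following form.

\begin{definition}\label{def:admissible}
Let $(\Sigma,\gamma)$ be the conformal infinity or a boundary component of a spin manifold $X$, and let $\cS_\Sigma$ be its spinor bundle. A number $b\ge0$ is \emph{admissible} if there exist
\begin{itemize}
\item a flat oriented Euclidean plane bundle $\cE$ over $X$,
\item a parallel one-form $\omega$ of length $b$ on $\Sigma$,
\item a section $\varphi$ of $\cS_\Sigma\otimes_\bR\cE$ over $\Sigma$,
\end{itemize}
such that, in local parallel frames of $\cE$,
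\begin{equation}\label{eqn:phi}
\varphi=\varphi_0\otimes\Big(\cos\frac\theta2,\ \sin\frac\theta2\Big),
\end{equation}
where $\varphi_0$ is a local parallel unit spinor and $d\theta=\omega$. In particular, $\gamma$ is Ricci-flat.
\end{definition}

\begin{theorem}\label{thm:mass}
Let $(M,g)$ be an asymptotically locally hyperbolic spin manifold of dimension $n\ge3$, with $R_g\ge -n(n-1)$ and with $H\ge-(n-1)$ on $\p M$. If $b$ is admissible for the conformal infinity $\Sigma$, then
\[
m(M,g)\ge-\Big(\frac{2b}{n}\Big)^n.
\]
If equality holds and $b>0$, then $M$ is a flat plane bundle over a closed Ricci-flat manifold, and $g$ is given by \eqref{eqn:HM} in flat local trivializations. This bundle is trivial if $\cE$ is, and its base is a flat torus if $\Sigma$ is a torus.
\end{theorem}

\begin{theorem}\label{thm:fill-in}
Let $(\Omega,g)$ be a compact spin manifold of dimension $n\ge3$ with $R_g\ge -n(n-1)$. Let $\Sigma$ be a boundary component on which $H>0$, and suppose that $H\ge-(n-1)$ on all other components. If $b$ is admissible for $\Sigma$, then $\int_\Sigma H\le W(b)\vol(\Sigma)$.
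\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:main-mass}, \ref{thm:main-fill-in} and \ref{thm:tori}]
On $S^1_L\times N$, let $\theta$ be the angular coordinate, let $\cE$ be trivial, and let $\varphi_0$ be a parallel unit spinor on $\bR\times N$. Both factors in \eqref{eqn:phi} change sign around the circle, so $b=2\pi/L$ is admissible.

On a flat torus, let $\omega$ attain the minimum in the definition of $b_X$. The character $v\mapsto(-1)^{\epsilon(v)}e^{i\omega(v)/2}$ of $\Lambda$ is trivial on $K$. Since $U(1)$ is divisible, it extends to $H_1(X;\bZ)$, and so defines a flat bundle $\cE$ over $X$. If $\varphi_0$ is constant and $\theta=\omega(x)$ on $\bR^{n-1}$, then \eqref{eqn:phi} descends to $\Sigma$. Hence $b_X$ is admissible. It remains to apply Theorems \ref{thm:mass} and \ref{thm:fill-in}.
\end{proof}

We now describe the idea of the proof. There is no parallel spinor on $S^1_L\times N$ to start Witten's argument with, but the pair of spinors \eqref{eqn:phi} is globally defined. Its two members are proportional, and their ratio winds once around $\bR P^1$. If $\theta$ does not extend to the interior, the two spinors must therefore become linearly independent or vanish there. We measure their independence by a number $s\in[0,1]$, and we let the zeroth order term of the Dirac equation depend on $s$. Thus $s$ serves as a radial coordinate which the spinors themselves provide; in the Horowitz--Myers metric it equals $\Up^{1-n}$. The dependence on $s$ creates first order error terms in the Weitzenb\"ock formula. The main point, Proposition \ref{prop:pointwise}, is that the gradient term absorbs them with no loss in the constant.

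For $s=0$ our identity is the linear one used by Min-Oo \cite{Min-Oo}, X.~Wang \cite{XWang} and Chru\'sciel--Herzlich \cite{CH}. Zeroth order terms which depend on an auxiliary scalar field occur in the work of Townsend \cite{Townsend}. Our boundary condition is the one in \cite{HMR} and \cite{Baer}. The passage from mass to total mean curvature in Section \ref{sec:fill-in} follows \cite{Shi-Tam} and \cite{YWang}.

\section{A Nonlinear Dirac Equation}
\subsection{The Weitzenb\"ock Formula}
Let $(\Omega,g)$ be a compact spin manifold of dimension $n\ge 3$, and let $\cE$ be a flat oriented Euclidean plane bundle over $\Omega$. We regard the complex spinor bundle $\cS$ as a real bundle, with the real part of the Hermitian product as its metric. Let $c(v)$ be $\pm\sqrt{-1}$ times Clifford multiplication by $v$, for a fixed choice of sign. Then $c(v)$ is symmetric and $c(v)^2=|v|^2$. For an orthonormal frame $e_1,\dots,e_n$ we write $c_j=c(e_j)$ and
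\[
\cD=\sum_j c_j\nabla_j .
\]
These operators act on $\cS\otimes_\bR\cE$. Endomorphisms of $\cE$ also act on this bundle, and they commute with $c(v)$.

Let $\nu$ be the outward unit normal. Along the boundary we write $\psi=\psi^++\psi^-$, where $c(\nu)\psi^\pm=\pm\psi^\pm$, and we denote the eigenbundles of $c(\nu)$ in $\cS$ by $\cS^\pm$. The spin connection and the Dirac operator of the boundary are
\begin{equation}\label{eqn:boundary-connection}
\nabla^\p_v=\nabla_v-\frac12c(\nabla_v\nu)c(\nu),\qquad D^\p=\sum_{j<n}c_jc(\nu)\nabla^\p_j ,
\end{equation}
where $e_n=\nu$. The operator $D^\p$ is self-adjoint and anticommutes with $c(\nu)$, and
\begin{equation}\label{eqn:normal}
\nabla_\nu-c(\nu)\cD=D^\p-\frac H2 .
\end{equation}
Since $\cE$ is flat, $\cD^2=-\nabla^*\nabla-\frac14R_g$. Integration by parts gives
\begin{align}
2\int_\Omega\la\cD\psi,\psi\ra&=\int_{\p\Omega}\big(|\psi^+|^2-|\psi^-|^2\big),\label{eqn:Green}\\
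\int_\Omega\Big(|\nabla\psi|^2+\frac{R_g}{4}|\psi|^2-|\cD\psi|^2\Big)&=\int_{\p\Omega}\Big(\la D^\p\psi,\psi\ra-\frac H2|\psi|^2\Big).\label{eqn:Weitzenboeck}
\end{align}
Both formulas extend to $\psi\in H^1$, with $\int\la D^\p\psi,\psi\ra$ read as the pairing of $H^{-1/2}$ and $H^{1/2}$.

\subsection{The Nonlinearity}
Let $s,t\in[0,1]$ be related by $s^2+t^2=1$. For $s>0$ we define
\[
p=\sqrt{1-s^\kappa},\qquad h=\frac{(n-1)p}{2t},\qquad \beta=\frac{n(n-1)s^{\kappa-2}}{8h},
\]
and
\[
\alpha=\frac{np}{2}-s^2(\dot h+\dot\beta),
\]
where a dot denotes $d/dt$. Since $p^2=1-(1-t^2)^{\kappa/2}$, the functions $p/t$, $h$ and $\beta$ are smooth positive functions of $t^2\in[0,1)$. At $s=0$ we put $p=1$ and $h=\frac{n-1}2$.

\begin{lemma}\label{lem:functions}
For $s>0$ the following hold.
\begin{enumerate}[(i)]
\item $\frac12\le h\le\frac{n-1}{2}$ and $h\le\beta\le s^{\kappa-2}h$.
\item $t\dot h=\beta-h$.
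\item $|\alpha|\le t\beta$.
\item $h+s^2\beta\ge\frac{n-1}{2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By continuity we may assume that $t>0$. Put $y=p/t$ and $\varrho=\beta/h$, so that $h=\frac{n-1}2y$ and $\varrho=\frac{\kappa}{2}s^{\kappa-2}y^{-2}$. Note that $1<\kappa\le\frac32$. We have $y\le1$, because $s^\kappa\ge s^2$. Integrating $x\le x^{\kappa-1}\le s^{\kappa-2}x$ over $x\in[s,1]$ gives
\[
\frac\kappa2\le y^2\le\frac\kappa2s^{\kappa-2}.
\]
This proves (i). Differentiating $th=\frac{n-1}2p$ gives $h+t\dot h=\frac{n}{4p}ts^{\kappa-2}=\beta$, which is (ii).

The logarithmic derivative of $h\beta$ is $(2-\kappa)t/s^2$. Together with (ii), this yields
\[
s^2(\dot h+\dot\beta)=(2-\kappa)t\beta-\frac{s^2(\beta-h)^2}{th}.
\]
Since $\frac{np}2=\kappa th$, we obtain
\[
\frac{\alpha}{th}=\kappa-(2-\kappa)\varrho+\frac{s^2(\varrho-1)^2}{t^2}.
\]
By (i), $0\le s^2(\varrho-1)\le t^2$, so the last term lies between $0$ and $\varrho-1$. Therefore
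\[
-\varrho\le\frac{\alpha}{th}\le(\kappa-1)(1+\varrho)\le\varrho,
\]
which is (iii). Finally, $s^\kappa=1-p^2\ge1-y^2$, and so
\[
h+s^2\beta=\frac{n-1}2\Big(y+\frac{\kappa s^\kappa}{2y}\Big)\ge\frac{n-1}{2}\cdot\frac{1+y^2}{2y}\ge\frac{n-1}2 .\qedhere
\]
\end{proof}

We now work in a single fiber of $\cS\otimes_\bR\cE$, and identify the fiber of $\cE$ with $\bR^2$. By the singular value decomposition, every $\psi\neq0$ can be written as
\begin{equation}\label{eqn:SVD}
\psi=|\psi|\,\big(a_1\,\psi_1\otimes u+a_2\,\psi_2\otimes u^\perp\big),
\end{equation}
where $a_1\ge a_2\ge0$, $a_1^2+a_2^2=1$, the spinors $\psi_1,\psi_2$ are orthonormal, and
\[
u=\Big(\cos\frac\vartheta2,\sin\frac\vartheta2\Big),\qquad u^\perp=\Big(-\sin\frac\vartheta2,\cos\frac\vartheta2\Big).
\]
We associate with $\psi$ the numbers
\[
s=2a_1a_2,\qquad t=a_1^2-a_2^2,
\]
and we evaluate $p,h,\beta,\alpha$ at these values. Thus $s=0$ if and only if $\psi$ has rank one. Let
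\[
\tau_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad \tau_2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\begin{aligned}\tau&=\cos\vartheta\,\tau_1+\sin\vartheta\,\tau_2,\\ \tau^\perp&=-\sin\vartheta\,\tau_1+\cos\vartheta\,\tau_2.\end{aligned}
\]
Then $\tau u=u$, $\tau u^\perp=-u^\perp$, and $\tau^\perp$ interchanges $u$ and $u^\perp$. Moreover,
\begin{equation}\label{eqn:U}
U:=|\psi|^{-2}\big(\la\tau_1\psi,\psi\ra,\la\tau_2\psi,\psi\ra\big)=t\,(\cos\vartheta,\sin\vartheta).
\end{equation}
In particular, $t^2$ and $t\tau$ are smooth functions of $\psi\ne0$. If $t=0$, then $\vartheta$ may be chosen arbitrarily.

For $s>0$ we define
\[
\Gamma=h+\beta(1-t\tau),\qquad \Phi(\psi)=\Gamma\psi+\frac p2\,\tau\psi,\qquad J_j(\psi)=\la c_j\psi,\Gamma\psi\ra .
\]
Both $\Phi$ and the vector $J=\sum_jJ_je_j$ are smooth on $\{s>0\}$ and independent of the choice of frames. They are homogeneous of degree one and two, respectively. Finally, let
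\begin{equation}\label{eqn:Theta-definition}
\Theta_j(\psi)=c_j\Phi(\psi)-\frac12\grad J_j(\psi),
\end{equation}
where the gradient is taken in the fiber.

To compute $\Theta$, we introduce the vectors $V_{kl}=\sum_j\la c_j\psi_k,\psi_l\ra e_j$ and
\[
P=\frac12(V_{11}+V_{22}),\qquad Z=\frac12(V_{11}-V_{22}),\qquad Y=V_{12}.
\]
For $|\psi|=1$, the decomposition \eqref{eqn:SVD} gives
\begin{equation}\label{eqn:currents}
\begin{gathered}
\la c_j\psi,\psi\ra=P_j+tZ_j,\qquad \la c_j\psi,\tau\psi\ra=tP_j+Z_j,\\
\la c_j\psi,\tau^\perp\psi\ra=sY_j .
\end{gathered}
\end{equation}
Since $\tau\tau^\perp$ is skew-symmetric, we also have
\begin{equation}\label{eqn:products}
\begin{gathered}
\la c_j\tau\psi,(\tau-t)\psi\ra=s^2P_j,\qquad \la c_j\tau\psi,\tau^\perp\psi\ra=0,\\
|(\tau-t)\psi|=|(1-t\tau)\psi|=s,\qquad |\tau^\perp\psi|=1,
\end{gathered}
\end{equation}
and the three elements $\psi$, $(\tau-t)\psi$, $\tau^\perp\psi$ are mutually orthogonal.

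\begin{lemma}\label{lem:Theta}
Put $F=hZ+(\alpha-\frac p2)P$. For $s>0$ we have
\begin{equation}\label{eqn:Theta}
\Theta_j(\psi)=\frac p2\,c_j\tau\psi+F_j\,(\tau-t)\psi+s\beta\,Y_j\,\tau^\perp\psi .
\end{equation}
The maps $\Phi$ and $\Theta_j$ extend continuously to the whole fiber, and $J$ extends to a $C^1$ map. For $s=0$, the extensions are
\[
\Phi=\frac n2\psi,\qquad \Theta_j=\frac12c_j\psi,\qquad J_j=\frac{n-1}{2}\la c_j\psi,\psi\ra .
\]
\end{lemma}
\begin{proof}
We may assume that $|\psi|=1$. We may also assume that $t>0$, since the case $t=0$ follows by varying $a_1,a_2$ in \eqref{eqn:SVD}. By \eqref{eqn:U},
\[
\grad t=2(\tau-t)\psi,\qquad \grad\vartheta=\frac2t\,\tau^\perp\psi .
\]
Using Lemma \ref{lem:functions}(ii), we find
\[
\p_t\Gamma=(\dot h+\dot\beta)(1-t\tau)-h\tau,\qquad \p_\vartheta\Gamma=-t\beta\,\tau^\perp .
\]
Hence \eqref{eqn:currents} and the identity $th=\frac{n-1}2p$ imply
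\begin{align*}
\la c_j\psi,(\p_t\Gamma)\psi\ra&=\Big(\frac{np}2-\alpha\Big)P_j-h(tP_j+Z_j)=-F_j,\\
\la c_j\psi,(\p_\vartheta\Gamma)\psi\ra&=-ts\beta\,Y_j .
\end{align*}
It follows that
\[
\frac12\grad J_j=c_j\Gamma\psi-F_j(\tau-t)\psi-s\beta\,Y_j\,\tau^\perp\psi,
\]
which is \eqref{eqn:Theta}.

By Lemma \ref{lem:functions}, $|F|\le C\beta$ and $s\beta\le Cs^{\kappa-1}$. In view of \eqref{eqn:products}, the maps $\Phi$, $J$ and $\Theta_j$ converge to the stated values as $s\to0$. By homogeneity they are also continuous at $\psi=0$. In particular, $\grad J_j$ extends continuously. The elements of rank at most one form an algebraic set of codimension at least three, so every line segment is a limit of segments which avoid them. Applying the fundamental theorem of calculus on these segments shows that $J$ is $C^1$.
\end{proof}

By homogeneity, $|\Phi|+|\Theta|+|\grad J|\le C|\psi|$. Lemma \ref{lem:functions}(iv) gives
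\begin{equation}\label{eqn:coercive}
\la\Phi(\psi),\psi\ra\ge\la\Gamma\psi,\psi\ra=(h+s^2\beta)|\psi|^2\ge\frac{n-1}2|\psi|^2,
\end{equation}
where $\Gamma\psi$ means $\frac{n-1}{2}\psi$ if $s=0$.

\subsection{The Pointwise Inequality}
We define the continuous function
\[
\cR(\psi)=|\Phi(\psi)|^2-\sum_j|\Theta_j(\psi)|^2-\frac{n(n-1)}4|\psi|^2 .
\]

\begin{proposition}\label{prop:pointwise}
We have $\cR(\psi)\ge0$ for all $\psi$. If $s>0$ and $\cR(\psi)=0$, then $P=0$, the vectors $Z$ and $Y$ are orthonormal, and
\[
c(Z)\psi_1=\psi_1,\qquad c(Y)\psi_1=\psi_2 .
\]
\end{proposition}
\begin{proof}
We may assume that $|\psi|=1$ and $s>0$. We can write
\[
\Phi=\frac{np}{2}\,\tau\psi+(h+\beta)(1-t\tau)\psi,
\]
and the two summands are orthogonal. Therefore
\[
|\Phi|^2=\frac{n^2p^2}4+s^2(h+\beta)^2 .
\]
From \eqref{eqn:products} and \eqref{eqn:Theta} we obtain
\begin{align*}
\sum_j|\Theta_j|^2&=\frac{np^2}4+s^2\big(p\la F,P\ra+|F|^2+\beta^2|Y|^2\big)\\
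&=\frac{np^2}4+s^2\Big(|hZ+\alpha P|^2-\frac{p^2}4|P|^2+\beta^2|Y|^2\Big).
\end{align*}
By the definition of $\beta$, we have $2s^2h\beta=\frac{n(n-1)}4(1-p^2)$. Consequently,
\begin{equation}\label{eqn:R}
\cR=s^2\Big(h^2+\beta^2-|hZ+\alpha P|^2-\beta^2|Y|^2\Big)+\frac{s^2p^2}{4}|P|^2 .
\end{equation}
It suffices to show that
\begin{equation}\label{eqn:ellipse}
|hZ+\alpha P|^2+\beta^2|Y|^2\le h^2+\beta^2 .
\end{equation}

For every unit spinor $\chi$, the vector $\sum_j\la c_j\chi,\chi\ra e_j$ has length at most one. Given $\mu\in[-1,1]$, we apply this to
\[
\chi=\sqrt{\tfrac{1+\mu}2}\,\psi_1\pm\sqrt{\tfrac{1-\mu}2}\,\psi_2 .
\]
The corresponding vectors are $P+\mu Z\pm\sqrt{1-\mu^2}\,Y$, and the parallelogram law gives
\begin{equation}\label{eqn:parallelogram}
|P+\mu Z|^2+(1-\mu^2)|Y|^2\le1 .
\end{equation}
In particular, $V_{11}$, $V_{22}$ and $Y$ have length at most one.

If $|\alpha|\le h$, then $hZ+\alpha P=\frac{h+\alpha}2V_{11}-\frac{h-\alpha}2V_{22}$ has length at most $h$, and \eqref{eqn:ellipse} follows. If $|\alpha|>h$, we take $\mu=h/\alpha$ in \eqref{eqn:parallelogram} and get
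\[
|hZ+\alpha P|^2+(\alpha^2-h^2)|Y|^2\le\alpha^2 .
\]
By Lemma \ref{lem:functions}(iii), the number $h^2+\beta^2-\alpha^2$ is positive. Adding this multiple of the inequality $|Y|^2\le1$ gives \eqref{eqn:ellipse}.

Now suppose that $\cR=0$. Then $pP=0$ by \eqref{eqn:R}. If $p=0$, then $t=0$ and hence $\alpha=0$. Thus $\alpha P=0$ in either case, and \eqref{eqn:R} forces $|Z|=|Y|=1$. The equation $|Z|=1$ implies that $V_{11}=-V_{22}=Z$, so $P=0$. The equations $\la c(Z)\psi_1,\psi_1\ra=1$ and $\la c(Y)\psi_1,\psi_2\ra=1$ give $c(Z)\psi_1=\psi_1$ and $c(Y)\psi_1=\psi_2$. Finally, $\la Y,Z\ra=\la c(Z)\psi_1,\psi_2\ra=0$.
\end{proof}

\subsection{The Boundary Value Problem}
\begin{lemma}\label{lem:existence}
For every smooth section $\varphi$ of $\cS^+\otimes_\bR\cE$ over $\p\Omega$, there is an $H^1$ section $\psi$ of $\cS\otimes_\bR\cE$ such that
\begin{equation}\label{eqn:BVP}
\begin{cases}\cD\psi=\Phi(\psi)&\text{in }\Omega,\\ \psi^+=\varphi&\text{on }\p\Omega.\end{cases}
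\end{equation}
\end{lemma}
\begin{proof}
The boundary condition is elliptic, so the map
\[
H^1\to L^2\oplus H^{1/2},\qquad \psi\mapsto(\cD\psi-\psi,\ \psi^+)
\]
is Fredholm; see \cite{BB} and \cite[Section 2]{Baer}. Its kernel is trivial by \eqref{eqn:Green}. The same formula shows that the adjoint problem $-\cD\psi-\psi=0$, $\psi^-=0$ has only the trivial solution. Hence the map is an isomorphism.

For $\chi\in L^2$, let $T(\chi)$ be the solution $\psi$ of $\cD\psi-\psi=\Phi(\chi)-\chi$ with $\psi^+=\varphi$. Since $\Phi$ is continuous with linear growth, $T:L^2\to L^2$ is continuous and compact. Suppose that $\psi=\mu T(\psi)$ for some $\mu\in[0,1]$. Then
\[
\cD\psi=(1-\mu)\psi+\mu\Phi(\psi),\qquad \psi^+=\mu\varphi .
\]
By \eqref{eqn:Green} and \eqref{eqn:coercive}, we have $2\int_\Omega|\psi|^2\le\int_{\p\Omega}|\varphi|^2$. The Leray--Schauder theorem \cite[Theorem 11.3]{GT} now provides a fixed point of $T$.
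\end{proof}

For a section $\psi$, we write
\[
\cI(\psi)=\sum_j|\nabla_j\psi-\Theta_j(\psi)|^2+\cR(\psi)+\frac{R_g+n(n-1)}4|\psi|^2 .
\]
If $R_g\ge-n(n-1)$, all three terms are non-negative.

\begin{proposition}\label{prop:estimate}
Let $\Sigma$ be a component of $\p\Omega$. Suppose that $H\ge1$ on $\Sigma$ and $H\ge-(n-1)$ on $\p\Omega\setminus\Sigma$. Suppose that $\varphi$ vanishes on $\p\Omega\setminus\Sigma$, and that on $\Sigma$ it is locally of the form \eqref{eqn:phi}, where $\varphi_0$ is a unit section of $\cS^+$ and
\[
|D^\p\varphi_0|\le\ve,\qquad |d\theta|\le b
\]
for constants $\ve$ and $b$. Put $b_1=b+2\ve$. Then every solution of \eqref{eqn:BVP} satisfies
\[
2\int_\Omega\cI(\psi)\le\int_\Sigma\Big(W(b)-H+4b_1^2\,|W(b)-H|+8\ve b_1\Big).
\]
\end{proposition}
\begin{proof}
The map $J$ is $C^1$ with $|\grad J|\le C|\psi|$, and it is invariant under parallel transport. Hence $J(\psi)\in W^{1,1}$, and \eqref{eqn:Theta-definition} gives
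\[
\Div J(\psi)=2\la\cD\psi,\Phi(\psi)\ra-2\sum_j\la\Theta_j(\psi),\nabla_j\psi\ra .
\]
Since $\cD\psi=\Phi(\psi)$, it follows that
\[
|\nabla\psi|^2+\frac{R_g}4|\psi|^2-|\cD\psi|^2+\Div J(\psi)=\cI(\psi).
\]
We integrate and use \eqref{eqn:Weitzenboeck}. As $D^\p$ is self-adjoint and interchanges $\cS^+$ and $\cS^-$, we obtain
\[
2\int_\Omega\cI(\psi)=\int_{\p\Omega}\cB,\qquad \cB=4\la D^\p\varphi,\psi^-\ra+2\la J,\nu\ra-H|\psi|^2 .
\]
On $\p\Omega\setminus\Sigma$ we have $c(\nu)\psi=-\psi$, so $\la J,\nu\ra=-\la\Gamma\psi,\psi\ra$. By \eqref{eqn:coercive}, $\cB\le0$ there.

On $\Sigma$, let $w=(\cos\frac\theta2,\sin\frac\theta2)$ and $w^\perp=(-\sin\frac\theta2,\cos\frac\theta2)$. We write
\[
\psi=(\varphi_0+\zeta)\otimes w+\eta\otimes w^\perp,\qquad \zeta,\eta\in\cS^- .
\]
Let $G$ be the Gram matrix of the spinors $\varphi_0+\zeta$ and $\eta$. By \eqref{eqn:SVD}, it represents the endomorphism $\frac12|\psi|^2(1+t\tau)$ in the basis $w,w^\perp$. Its determinant is at least $|\eta|^2$, because $\varphi_0$ is a unit spinor orthogonal to $\zeta$ and $\eta$. The difference of its eigenvalues is at least the difference of its diagonal entries. Thus
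\begin{equation}\label{eqn:Gram}
2|\eta|\le s|\psi|^2,\qquad 1-|\psi^-|^2\le t|\psi|^2 .
\end{equation}
Moreover, $\la(1-t\tau)w,w\ra=2|\eta|^2/|\psi|^2$. For $s>0$, we conclude that
\begin{equation}\label{eqn:flux}
\begin{split}
\la J,\nu\ra&=2\la\Gamma\varphi,\varphi\ra-\la\Gamma\psi,\psi\ra\\
&=2h+\frac{4\beta|\eta|^2}{|\psi|^2}-(h+s^2\beta)|\psi|^2\le h\,(1-|\psi^-|^2).
\end{split}
\end{equation}
For $s=0$, the two outer expressions in \eqref{eqn:flux} are equal. Next,
\[
D^\p\varphi=D^\p\varphi_0\otimes w+\frac12c(\nabla\theta)c(\nu)\varphi_0\otimes w^\perp,
\]
so that
\begin{equation}\label{eqn:cross}
4\la D^\p\varphi,\psi^-\ra\le4\ve|\psi^-|+2b|\eta| .
\end{equation}

We now distinguish two cases. If $|\psi^-|\ge2b_1$, then the right side of \eqref{eqn:cross} is at most $2b_1|\psi^-|\le H|\psi^-|^2$. By \eqref{eqn:flux}, $2\la J,\nu\ra\le n-1$. Hence
\[
\cB\le n-1-H\le W(b)-H .
\]
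If $|\psi^-|\le2b_1$, we combine \eqref{eqn:Gram}, \eqref{eqn:flux} and \eqref{eqn:cross} with the identity $2th=(n-1)p$. This gives
\begin{align*}
\cB&\le8\ve b_1+\big(bs+(n-1)p-H\big)|\psi|^2\\
&\le8\ve b_1+(W(b)-H)(1+|\psi^-|^2).
\end{align*}
In both cases $\cB$ is bounded by the integrand in the statement.
\end{proof}

\begin{remark}\label{rem:chirality}
The section in Definition \ref{def:admissible} can be regarded as a section of $\cS^+\otimes_\bR\cE$. If $n$ is even, then $\cS^+$ is isomorphic to $\cS_\Sigma$ as a bundle with metric and connection. If $n$ is odd, then $\cS^\pm$ are the half-spinor bundles of $\Sigma$. In this case we replace $\varphi$ by a normalized non-zero component, and choose the sign in the definition of $c$ accordingly.
\end{remark}

\section{Proof of Theorem \ref{thm:mass}}
\subsection{The Mass Inequality}
For large $r$, let $M_r$ be the compact region cut off by $\Sigma_r=\{r\}\times\Sigma$, and write the induced metric on $\Sigma_r$ as $r^2\gamma_r$. By \eqref{eqn:ALH},
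\[
|\gamma_r-\gamma|_\gamma=O(r^{-n}),\qquad |\nabla^\gamma\gamma_r|_\gamma=O(r^{1-n}),
\]
and the mean curvature of $\Sigma_r$ is
\[
H=n-1-\frac n2\,r^{-n}\tr_\gamma Q+o(r^{-n}).
\]
We transfer the section $\varphi$ of Definition \ref{def:admissible} to $\Sigma_r$ by the isometric identification of spinor bundles of Bourguignon and Gauduchon \cite{BG}. Under this identification, the spin connections of $\gamma$ and $\gamma_r$ differ by $O(|\nabla^\gamma\gamma_r|)$. Hence Proposition \ref{prop:estimate} applies to $M_r$, with $\ve=O(r^{-n})$ and with $b$ replaced by $b_r=br^{-1}(1+O(r^{-n}))$.

By \eqref{eqn:W}, we have $|W(b_r)-H|=O(r^{-n})$ and
\[
W(b_r)-H\le\frac12r^{-n}\Big(\Big(\frac{2b}n\Big)^n+n\tr_\gamma Q\Big)+o(r^{-n}).
\]
The other two terms in the integrand of Proposition \ref{prop:estimate} are $O(r^{-n-1})$. Let $\psi_r$ be $\sqrt r$ times a solution of \eqref{eqn:BVP} on $M_r$. Since $\cI$ is homogeneous of degree two, we obtain
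\begin{equation}\label{eqn:mass-estimate}
0\le\int_{M_r}\cI(\psi_r)\le\frac14\vol(\Sigma)\Big(m(M,g)+\Big(\frac{2b}{n}\Big)^n\Big)+o(1).
\end{equation}
Letting $r\to\infty$ proves the inequality.

\subsection{The Case of Equality}
From now on we assume that $b>0$ and $m(M,g)=-(\frac{2b}n)^n$. The mass is then negative, so the inequality just proved shows that
\begin{equation}\label{eqn:not-zero}
\text{$0$ is not admissible.}
\end{equation}

\begin{lemma}\label{lem:limit}
There is a nowhere vanishing $C^1$ section $\psi$ of $\cS\otimes_\bR\cE$ over $M$ such that $\nabla_j\psi=\Theta_j(\psi)$ and $\cR(\psi)=0$ in $M$, and $\psi^+=0$ on $\p M$.
\end{lemma}
\begin{proof}
Choose $r_k\to\infty$, and put $\psi^{(k)}=\psi_{r_k}$ and $\xi^{(k)}=\nabla\psi^{(k)}-\Theta(\psi^{(k)})$. By \eqref{eqn:mass-estimate}, $\|\xi^{(k)}\|_{L^2}\to0$ and $\int\cR(\psi^{(k)})\to0$.

We first show that the sections do not converge to zero. By \eqref{eqn:Theta}, $\la\Theta_j(\psi),\psi\ra=\frac p2\la c_j\tau\psi,\psi\ra$. Therefore
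\begin{equation}\label{eqn:Kato}
\big|\nabla|\psi^{(k)}|\big|\le\frac12|\psi^{(k)}|+|\xi^{(k)}|
\end{equation}
almost everywhere. Consider
\[
f_k(r)=r^{-1/2}\int_\Sigma|\psi^{(k)}(r,\cdot)|\,d\vol_\gamma .
\]
The boundary condition gives $f_k(r_k)\ge\vol(\Sigma)$. Since $|r\p_r|_g=1+O(r^{-n})$, the inequality \eqref{eqn:Kato} implies
\[
f_k'(r)\le Cr^{-n-1}f_k(r)+Cr^{-3/2}\int_\Sigma|\xi^{(k)}(r,\cdot)|\,d\vol_\gamma
\]
for $r\ge r_1$, where $r_1$ is a fixed large number. By the Cauchy--Schwarz inequality, the integral of the last term over $[r_1,r_k]$ is at most $C\|\xi^{(k)}\|_{L^2}$. Gronwall's lemma shows that $f_k$ has a uniform positive lower bound on $[r_1,r_k]$ for large $k$. After multiplying by bounded constants, we may therefore assume that $\psi^{(k)}$ has norm one in $L^2(M_{2r_1})$.

Next, we note that any $H^1$ solution of $\nabla\psi=\Theta(\psi)$ satisfies $|\nabla\psi|\le C|\psi|$. It is therefore continuous by the Sobolev inequality, and hence $C^1$. On a connected domain it vanishes either everywhere or nowhere.

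We claim that $\psi^{(k)}$ is bounded in $L^2(M_r)$ for each fixed $r$. If not, we divide a subsequence by its norm. The resulting sections are bounded in $H^1(M_r)$, and they subconverge to a non-zero solution of $\nabla\psi=\Theta(\psi)$ which vanishes on $M_{2r_1}$. This is impossible.

Thus a subsequence converges weakly in $H^1$ and strongly in $L^2$ on each $M_r$. Since $\Theta$ and $\cR$ are continuous and homogeneous, the limit has the stated properties.
\end{proof}

On the set $\{s>0\}$, the section $\psi$ is smooth and Proposition \ref{prop:pointwise} applies. In particular $P=0$, and so
\begin{equation}\label{eqn:parallel}
\nabla_v\psi=\frac p2c(v)\tau\psi+h\la Z,v\ra(\tau-t)\psi+s\beta\la Y,v\ra\tau^\perp\psi .
\end{equation}
We differentiate \eqref{eqn:U} in a parallel frame of $\cE$ and use \eqref{eqn:products}. This gives
\begin{equation}\label{eqn:dU}
dU(v)=2s^2h\la Z,v\ra(\cos\vartheta,\sin\vartheta)+2s\beta\la Y,v\ra(-\sin\vartheta,\cos\vartheta).
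\end{equation}
Where $0<s<1$, it follows that
\begin{equation}\label{eqn:gradients}
\nabla s=-(n-1)ps\,Z,\qquad \nabla\vartheta=\frac{2s\beta}{t}\,Y .
\end{equation}

\begin{lemma}\label{lem:rank-two}
We have $s>0$ everywhere, and $\p M$ is empty.
\end{lemma}
\begin{proof}
By \eqref{eqn:gradients}, $|\nabla\log s|\le n-1$ on $\{s>0\}$. Hence $s$ is either positive everywhere or identically zero.

Suppose that $s\equiv0$. Then $\nabla_j\psi=\frac12c_j\psi$, and \eqref{eqn:normal} implies that
\[
D^\p\psi^-=\frac{H-(n-1)}2\,\psi^+,\qquad D^\p\psi^+=\frac{H+n-1}2\,\psi^-
\]
on $\Sigma_r$. Since $D^\p$ is self-adjoint,
\[
\int_{\Sigma_r}(H+n-1)|\psi^-|^2=\int_{\Sigma_r}(H-(n-1))|\psi^+|^2 .
\]
For large $r$, it follows that $\psi^+\not\equiv0$ and $\|D^\p\psi^+\|_{L^2}\le Cr^{-n/2}\|\psi^+\|_{L^2}$. For the Dirac operator of $\gamma_r$, the factor becomes $Cr^{1-n/2}$, which tends to zero. As $\gamma_r\to\gamma$ in $C^1$, the normalized sections $\psi^+$ subconverge to a non-zero harmonic section over $(\Sigma,\gamma)$. The limit is parallel, because $\gamma$ is scalar-flat and $\cE$ is flat. It has rank one, because $\psi^+$ has rank at most one. Hence $0$ is admissible, contrary to \eqref{eqn:not-zero}.

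Thus $s>0$. At a point of $\p M$ we would have $c(\nu)\psi_k=-\psi_k$ for $k=1,2$, and so $P=-\nu$. This contradicts $P=0$.
\end{proof}

We can now identify the metric. Put
\[
\Up=s^{-\frac1{n-1}},\qquad q=\frac{2s^2\beta}{t}=\frac{n\Up^{-n}}{2p},\qquad N'=\{U=0\}=\{\Up=1\}.
\]
Then $p^2=1-\Up^{-n}$. At a point of $N'$ we have $s=1$ and $\beta=h$. By \eqref{eqn:dU}, $N'$ is therefore a submanifold of codimension two, and $dU$ maps its normal bundle conformally onto the flat plane bundle in which $U$ takes values. The latter bundle is trivial if $\cE$ is. On $M\setminus N'$, the equations \eqref{eqn:gradients} read
\begin{equation}\label{eqn:gradients-2}
\nabla\Up=p\Up\,Z,\qquad Y=\frac2n\,p\Up\,\nabla\vartheta .
\end{equation}

The contraction of $\psi$ with $u$ is $|\psi|a_1\psi_1$. We differentiate it using \eqref{eqn:parallel}, \eqref{eqn:gradients} and $du=\frac12u^\perp d\vartheta$. The terms involving $Y$ add up to
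\[
|\psi|\,s\beta a_2\Big(1+\frac1t\Big)\la Y,v\ra\psi_2=|\psi|a_1\,\frac q2\,\la Y,v\ra\,c(Y)\psi_1,
\]
since $1+t=2a_1^2$. Taking the component orthogonal to $\psi_1$, we obtain
\[
\nabla_v\psi_1=\frac12c(Av)\psi_1,\qquad Av=p\,(v-\la Z,v\ra Z)+q\la Y,v\ra Y .
\]
As $Z=V_{11}$, this implies that $\nabla_vZ=Av$. By \eqref{eqn:boundary-connection}, $\psi_1$ restricts to a local parallel spinor on each level set of $\Up$. In particular, these level sets are Ricci-flat.

By \eqref{eqn:gradients-2}, the unit vector field $Z$ is the gradient of
\[
x=\int_1^{\Up}\frac{dy}{y\sqrt{1-y^{-n}}},
\]
and its integral curves are geodesics. Since $M$ is complete, each of them reaches $N'$ after time $x$ when followed backwards. Hence $x$ is the distance from $N'$, and the normal exponential map of $N'$ is a diffeomorphism onto $M$. Let $\pi:M\to N'$ be the resulting projection. The function $\vartheta$ is constant along the normal geodesics, so it is the polar angle in a flat trivialization of the normal bundle.

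Consider the tensor $k=g-Z^\flat\otimes Z^\flat-Y^\flat\otimes Y^\flat$. Using $Z(p)=pq$ and \eqref{eqn:gradients-2}, we compute the Lie derivatives
\[
\mathcal L_Zg=2pk+2(p+q)Y^\flat\otimes Y^\flat,\qquad \mathcal L_ZZ^\flat=0,\qquad \mathcal L_ZY^\flat=(p+q)Y^\flat .
\]
Thus $\Up^{-2}k$ is invariant under the flow of $Z$. Letting $x\to0$, we see that it equals $\pi^*g_{N'}$. Therefore $g$ has the form \eqref{eqn:HM}. The level sets of $\Up$ are locally products, so $N'$ is Ricci-flat.

It remains to show that the connected manifold $N'$ is compact. Otherwise, the Thom isomorphism gives
\[
H^2(M_r,\Sigma_r;U(1))\cong H^2_c(M;U(1))\cong H^0_c(N';U(1))=0 .
\]
Then every flat Hermitian line bundle over $\Sigma$ extends to a flat bundle over $M$. We apply this to the trivial bundle with connection $d-\frac i2\omega$, and tensor $\cE$, viewed as a complex line bundle, with the extension. This makes $\varphi$ parallel, contrary to \eqref{eqn:not-zero}.

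Finally, suppose that $\Sigma$ is a torus. The end of $M$ is homotopy equivalent to a circle bundle over $N'$, so the first Betti number of $N'$ is at least $n-2$. By Bochner's theorem, $N'$ is a flat torus. This completes the proof of Theorem \ref{thm:mass}.\qed

\section{Proof of Theorem \ref{thm:fill-in}}\label{sec:fill-in}
\subsection{The Extension}\label{sec:extension}
We attach to $\Omega$ a quasi-spherical end, as in \cite{Bartnik}, \cite{Shi-Tam} and \cite{YWang}. To obtain the sharp constant, we model the end on the Horowitz--Myers metric.

Suppose first that $b>0$. Since $\omega$ is parallel, we can write $\gamma=b^{-2}\omega\otimes\omega+k$, where $k$ is parallel of rank $n-2$. For $\Up>1$, set
\[
p=\sqrt{1-\Up^{-n}},\qquad q=\frac{n\Up^{-n}}{2p}.
\]
Let $\Up(x)$, $x\ge0$, solve $\Up'=p\Up$, where the initial value $\Up_0$ is determined by $\frac{n}{2p\Up}=b$ at $x=0$. We define
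\[
b(x)=\frac{n}{2p\Up},\qquad \gamma_x=b(x)^{-2}\,\omega\otimes\omega+\frac{\Up^2}{\Up_0^2}\,k .
\]
Then $\gamma_0=\gamma$. The metrics $\gamma_x$ all have the same Levi-Civita connection, and $b(x)$ is admissible for $\gamma_x$. The metric $dx^2+\gamma_x$ is locally of the form \eqref{eqn:HM}. Its slices $\Sigma_x$ have mean curvature
\[
H_0=(n-1)p+q .
\]
The concave function $s\mapsto b(x)s+(n-1)\sqrt{1-s^\kappa}$ is critical at $s=\Up^{1-n}$, where it takes the value $H_0$. Hence
\[
H_0=W(b(x)).
\]
This also proves the last assertion of Theorem \ref{thm:main-fill-in}. From $p'=pq=\frac n2(1-p^2)$ and $q'=-npq-q^2$, we obtain
\begin{equation}\label{eqn:static}
H_0'+H_0^2+pH_0=n(n-1).
\end{equation}
If $b=0$, we take instead $\Up=e^x$, $p=1$, $q=0$, $b(x)=0$ and $\gamma_x=e^{2x}\gamma$. Then $H_0=n-1=W(0)$, and \eqref{eqn:static} still holds.

Let $w$ be a positive function on $[0,\infty)\times\Sigma$. In the metric $g_w=w^2dx^2+\gamma_x$, the slice $\Sigma_x$ has mean curvature $H=H_0/w$. Writing $A$ for its second fundamental form, we have
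\[
\p_xH=-\Delta_{\gamma_x}w-\frac w2\big(R_{g_w}+H^2+|A|^2\big),
\]
because the slices are scalar-flat. We compare this with the case $w=1$, in which the scalar curvature is $-n(n-1)$. It follows that $R_{g_w}=-n(n-1)$ if and only if
\begin{equation}\label{eqn:lapse}
H_0\,\p_x(w^{-1})=-\Delta_{\gamma_x}w+\frac{n(n-1)}2\,(w-w^{-1}).
\end{equation}

\begin{lemma}\label{lem:lapse}
For any smooth positive initial data, \eqref{eqn:lapse} has a smooth positive solution on $[0,\infty)\times\Sigma$, and $|w-1|\le C\Up^{-n}$. Moreover, the function
\[
\cF(x)=\Up\int_{\Sigma_x}(H_0-H)\,d\vol_{\gamma_x}
\]
is non-increasing.
\end{lemma}
\begin{proof}
The equation is parabolic. Its spatially constant solutions are
\[
w^{-2}=1+a\exp\Big(-\int_0^x\frac{n(n-1)}{H_0}\Big),\qquad a>-1 .
\]
We have $H_0=n-1+O(\Up^{-n})$, and $\Up$ is comparable to $e^x$. The maximum principle therefore bounds $w$ from above and below by positive constants, and gives $|w-1|\le C\Up^{-n}$. Long time existence then follows from the standard estimates for uniformly parabolic equations, as in \cite{Shi-Tam} and \cite[Section 2]{YWang}. Using \eqref{eqn:static} and \eqref{eqn:lapse}, we compute
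\begin{align*}
\cF'&=\Up\int_{\Sigma_x}\Big((H_0'+H_0^2+pH_0)(1-w^{-1})-H_0\,\p_x(w^{-1})\Big)\\
&=-\frac{n(n-1)}2\,\Up\int_{\Sigma_x}\frac{(w-1)^2}{w}\le0 .\qedhere
\end{align*}
\end{proof}

\subsection{Conclusion of the Proof}
We use the following consequence of the construction of Brendle, Marques and Neves.

\begin{lemma}[\cite{BMN}, see {\cite[Lemma A.2]{YWang}}]\label{lem:gluing}
Suppose that two compact Riemannian manifolds with scalar curvature at least $R_0$ are glued along isometric boundary components, and that the sum of the two outward mean curvatures is positive. Then for every $\delta>0$, the union carries a smooth metric with scalar curvature at least $R_0-\delta$, which agrees with the given metrics outside a small neighborhood of the interface.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:fill-in}]
Let $H_\Omega>0$ be the mean curvature of $\Sigma$ in $\Omega$, and fix $\mu\in(0,1)$. We solve \eqref{eqn:lapse} with the initial data for which $H=\mu H_\Omega$ on $\Sigma_0$. Fix $x$ so large that $H>1$ on $\Sigma_x$.

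By Lemma \ref{lem:gluing}, we can glue $([0,x]\times\Sigma,g_w)$ to $\Omega$ and obtain a smooth metric with scalar curvature at least $-n(n-1)-\delta$. The spin structure and the bundle $\cE$ extend over the collar. Multiplying the metric by $1+\frac{\delta}{n(n-1)}$ restores the lower bound $-n(n-1)$. It also preserves the condition $H\ge-(n-1)$ on the other boundary components. We apply Proposition \ref{prop:estimate} with $\ve=0$ to the rescaled metric, and let $\delta\to0$. Since $H_0=W(b(x))$, this gives
\[
\int_{\Sigma_x}(H_0-H)\ge-4\,b(x)^2\int_{\Sigma_x}|H_0-H| .
\]
Now $b(x)=O(\Up^{-1})$, $|H_0-H|=O(\Up^{-n})$ and $\vol(\Sigma_x)=O(\Up^{n-1})$. Hence $\cF(x)\ge-C\Up^{-2}$ for all large $x$. By monotonicity, $\cF(0)\ge0$. In other words,
\[
\mu\int_\Sigma H_\Omega\,d\vol_\gamma\le W(b)\vol(\Sigma).
\]
Letting $\mu\to1$ completes the proof.
\end{proof}

\begin{remark}
If $\p\Omega=\Sigma$ and $R_g\ge0$, we may apply Theorem \ref{thm:fill-in} to $\ell^2g$ for every $\ell>0$. Letting $\ell\to0$ and using \eqref{eqn:W}, we obtain $\int_\Sigma H\le b\vol(\Sigma)$. In particular, every mean convex spin fill-in of a flat torus with non-negative scalar curvature satisfies
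\[
\frac1{\vol(\Sigma)}\int_\Sigma H\,d\vol_\gamma\le2\lambda .
\]
Equality holds for the product of a flat disk and a torus with periodic spin structure.
\end{remark}

\end{document}
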